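\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Glie}{\mathfrak{g}}
\newcommand{\Hlie}{\mathfrak{h}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\demo}{\noindent {\it \small Proof:}\quad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title[Simple integrable representations of quantum affinizations]{Simple Integrable Representations of Quantum Affinizations and Elementary Quiver Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We classify all simple integrable representations with finite dimensional weight spaces of the quantum affinization $\U_q(\hat{\Glie})$ of a simply laced Kac-Moody algebra $\Glie$, with no highest weight assumption. Besides the $l$-highest and $l$-lowest weight modules there is a third class, indexed by the dimension vectors of the elementary regular representations of a quiver. It is non empty whenever $\Glie$ is infinite dimensional, and it always consists of finitely many families: three for quantum toroidal algebras of type $A$, and four in types $D$ and $E$. We construct these modules and compute their $q$-characters from the cohomology of semi-infinite quiver Grassmannians.\end{abstract}

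\maketitle

\tableofcontents

\section{Introduction}

Throughout, $q$ is a non zero complex number of infinite multiplicative order.

Drinfel'd's loop presentation \cite{Dri} of a quantum affine algebra can be written for any symmetrizable Kac-Moody algebra $\Glie$. It defines the quantum affinization $\U_q(\hat{\Glie})$ \cite{GKV, Jin, Nak}, which is a quantum toroidal algebra when $\Glie$ is affine. Following \cite{Her}, we call a representation integrable if its weight spaces are finite dimensional and its strings of weights along the simple roots are finite. For $\Glie$ of finite type the simple integrable representations are finite dimensional, and Chari-Pressley classified them \cite{CP2}. For general $\Glie$, Hernandez \cite{Her} classified those of $l$-highest weight, extending results of Miki \cite{Mik} and Nakajima \cite{Nak}, and constructed their $q$-characters and their fusion product. The highest weight theory has developed considerably since then (see \cite{HN, Neg} and references therein).

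When $\Glie$ is infinite dimensional there are other simple integrable representations. As far as we know, they have not been classified for any such $\Glie$. The analogous problem was solved for affine Lie algebras by Chari \cite{Cha}, for toroidal Lie algebras by Rao \cite{Rao}, and for quantum affine algebras by Chari-Greenstein \cite{CG}. In each case the answer includes a large supply of loop modules of level zero.

For quantum toroidal algebras of type $A$, modules of level zero arise from the Schur duality of Varagnolo-Vasserot \cite{VV}. The simplest is the vector representation (see \cite{FJMM}). Hernandez \cite{Her2} proposed to look for such ``extremal loop weight modules'' in general. For toroidal $sl_n$ with $n$ even, Mansuy \cite{Man} obtained from monomial crystals a module attached to the $\ell$-th fundamental weight, but only for $\ell=1,n/2,n-1$. We know of no general construction in types $D$ and $E$, and of no example in indefinite type.

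We solve the classification problem for all simply laced $\Glie$. The answer comes from quivers. Take the Dynkin graph of $\Glie$, or its bipartite double cover if it has an odd cycle, and orient it so that each vertex is a source or a sink. A non zero regular representation of this quiver is called elementary if it is not an extension of two non zero regular representations \cite{KL}. Our main result (theorem \ref{main}) is the following.

\medskip

\noindent{\it A simple integrable $\U_q(\hat{\Glie})$-module is of $l$-highest weight, or of $l$-lowest weight, or is a module $V(g,\lambda)$ attached to the dimension vector of an elementary representation, a spectral parameter and a normalization of the weights. Every such datum occurs. The $q$-character of $V(g,\lambda)$ is given by the cohomology of semi-infinite quiver Grassmannians.}

\medskip

There are only finitely many families of the third kind. For a quantum toroidal algebra they correspond to the exceptional tubes of a tame quiver and to its null root. So there are three families in type $A$, which explains Mansuy's three values of $\ell$, and four in types $D$ and $E$. Thus the level zero theory is far more rigid than that of toroidal Lie algebras. In indefinite type the finiteness follows from a theorem of Kerner-Lukas. By restriction we also obtain, for example for $\U_q(E_{10})$, simple integrable modules with finite multiplicities which have neither a highest nor a lowest weight.

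The proof treats the exponent of $q$ in the spectral parameter as a time. Lowering operators propagate towards the future and raising operators towards the past. The key point (proposition \ref{conf}) is that finite multiplicities forbid an $l$-weight to differ from a fixed one both in the far past and in the far future. This forces the module to be a union of highest weight modules for the operators of a half line of times, and these highest weights evolve like dimension vectors under reflection functors.

Several tools are borrowed. The decomposition of the currents according to the spectral parameter is that of \cite{MY, You}. Our geometric input is Nakajima's construction of standard modules \cite{Nak}. Grassmannians of general representations of a bipartite quiver appear in his work on cluster algebras \cite{Nak2}. Multiplying the currents by a function, and the operator which intertwines the two actions, come from shifted algebras and Baxter polynomials \cite{FH, FT, HZ}. Inductive limits of modules were used in a related way in \cite{FJMM, HJ}. We do not treat Cartan matrices which are not simply laced.

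The plan is the following. Section \ref{bck} fixes notation. In section \ref{elem} we study elementary modules and state theorem \ref{main}. In section \ref{loc} we localize the currents and bound their propagation (proposition \ref{cone}). Section \ref{cons} constructs the modules $V(g,\lambda)$ and computes their $q$-characters. Section \ref{class} shows that the list is complete. Consequences and examples are in section \ref{ex}.

\section{Background}\label{bck}

\subsection{Cartan matrix} Let $C=(C_{i,j})_{i,j\in I}$ be an indecomposable generalized Cartan matrix with $C_{i,j}\in\{0,-1\}$ for $i\neq j$. We suppose that $C$ is not of finite type. We write $i\sim j$ if $C_{i,j}=-1$, and we call $\Delta$ the resulting graph. We fix a realization $\Hlie$ of $C$ over $\QQ$, with simple roots $\alpha_i$ and simple coroots $\alpha_i^\vee$, and we fix a logarithm of $q$.

By \cite[theorem 4.3]{Kac} we can choose positive integers $\theta=(\theta_i)_{i\in I}$ such that $C\theta=0$ if $C$ is affine, and all entries of $C\theta$ are negative if $C$ is indefinite.

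\subsection{Quantum affinization} We use the definition of \cite{Her}, without central charge. The algebra $\U=\U_q(\hat{\Glie})$ has generators $k_h$ ($h\in\Hlie$), $h_{i,r}$ ($r\neq 0$) and $x^\pm_{i,r}$ ($r\in\ZZ$). For $f\in\CC[t^{\pm1}]$ define $x_i^\pm[f]$ by linearity from $x_i^\pm[t^r]=x_{i,r}^\pm$. Put
$$\phi_i^\pm(z)=\sum_{r\in\ZZ}\phi^\pm_{i,r}z^{-r}=k_{\pm\alpha_i^\vee}\exp\Big(\pm(q-q^{-1})\sum_{r\geq1}h_{i,\pm r}z^{\mp r}\Big).$$
Our $z$ is the inverse of the variable of \cite{Her}. The $k_h$ and $h_{i,r}$ commute, $k_0=1$, $k_hk_{h'}=k_{h+h'}$, $k_hx_j^\pm[f]k_{-h}=q^{\pm\alpha_j(h)}x_j^\pm[f]$, and
\begin{gather}
[h_{i,r},x_j^\pm[f]]=\pm\frac{[rC_{i,j}]_q}{r}\,x_j^\pm[t^rf],\label{hx}\\
[x^+_{i,r},x^-_{j,s}]=\delta_{i,j}\frac{\phi^+_{i,r+s}-\phi^-_{i,r+s}}{q-q^{-1}},\label{xx}\\
x_i^\pm[tf]x_j^\pm[f']-q^{\pm C_{i,j}}x_i^\pm[f]x_j^\pm[tf']=q^{\pm C_{i,j}}x_j^\pm[f']x_i^\pm[tf]-x_j^\pm[tf']x_i^\pm[f].\label{quad}
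\end{gather}
The Serre relations say that $x_i^\pm[f]$ and $x_j^\pm[f']$ commute if $C_{i,j}=0$, and that for $i\sim j$ the expression
$$x_i^\pm[f_1]x_i^\pm[f_2]x_j^\pm[f]-[2]_q\,x_i^\pm[f_1]x_j^\pm[f]x_i^\pm[f_2]+x_j^\pm[f]x_i^\pm[f_1]x_i^\pm[f_2]$$
is antisymmetric in $f_1,f_2$.

Let $\U^\pm$ be the subalgebra generated by the $x^\pm_{i,r}$, and $\U^0$ the one generated by the $k_h,h_{i,r}$. Then $\U=\U^-\U^0\U^+=\U^+\U^0\U^-$. We denote by $\hat U_i$ the quantum loop algebra of $sl_2$ attached to $i$, and by $\hat U_i^\pm$ its two halves.

\subsection{Integrable representations}

\begin{defi} A $\U$-module $V$ is integrable if it is the direct sum of the weight spaces $V_\mu=\{w\mid k_hw=q^{\mu(h)}w\ \forall h\}$, $\mu\in\Hlie^*$, these spaces are finite dimensional, and for all $\mu,i$ we have $V_{\mu+r\alpha_i}=0$ for $|r|\gg0$.\end{defi}

A monomial is a finite product $m=e^\lambda\prod_{i\in I,a\in\CC^*}Y_{i,a}^{u_{i,a}(m)}$, where $\lambda\in\Hlie^*$ satisfies $\lambda(\alpha_i^\vee)=\sum_au_{i,a}(m)$. It is dominant if all $u_{i,a}(m)\geq0$. Put
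$$\Psi_i^m(z)=\prod_a\Big(q\,\frac{z-aq^{-1}}{z-aq}\Big)^{u_{i,a}(m)},\qquad A_{i,a}=e^{\alpha_i}Y_{i,aq}Y_{i,aq^{-1}}\prod_{j\sim i}Y_{j,a}^{-1}.$$
For $v:I\times\CC^*\to\ZZ$ with finite support let $A^v=\prod A_{i,a}^{v(i,a)}$. Looking at the extreme variables in each coset of $q^\ZZ$, one sees that $A^v$ determines $v$.

An integrable module $V$ is a direct sum of finite dimensional $\hat U_i$-modules. So by \cite[proposition 1]{FR} we have $V=\bigoplus_mV_m$, where $V_m\subset V_\lambda$ is the generalized eigenspace on which $\phi_i^+(z)$ and $\phi_i^-(z)$ have as eigenvalues the expansions of $\Psi_i^m(z)$ at $\infty$ and at $0$. We say that $m$ occurs in $V$ if $V_m\neq0$. The $q$-character is $\chi_q(V)=\sum_m\dim(V_m)\,m$.

A simple integrable module is of $l$-highest weight (resp. $l$-lowest weight) if it has a non zero vector killed by all the $x_{i,r}^+$ (resp. $x_{i,r}^-$). Those of $l$-highest weight are the modules $L(m)$, indexed by the dominant monomials $m$ \cite{Her, Nak}.

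The formulas $x^\pm_{i,r}\mapsto x^\mp_{i,-r}$, $h_{i,r}\mapsto-h_{i,-r}$, $k_h\mapsto k_{-h}$ define an involution $\omega$ of $\U$. Twisting by $\omega$ replaces $Y_{i,a}$ by $Y_{i,a^{-1}}^{-1}$ and $A_{i,a}$ by $A_{i,a^{-1}}^{-1}$. The simple integrable modules of $l$-lowest weight are the twists $L(m)^\omega$. The words ``by symmetry'' will refer to $\omega$.

\section{Elementary modules and the main theorem}\label{elem}

This section describes the parameters of the classification, and then states it.

\subsection{Mesh modules} Choose a function $\tau:\CC^*\to\ZZ$ with $\tau(aq)=\tau(a)+1$. A pair $y=(i,a)\in I\times\CC^*$ is called a node, of colour $i$ and of time $\tau(y)=\tau(a)$. The variable $Y_{i,a}$ is given the same colour and time.

Consider the quiver whose vertices are the nodes, with an arrow $(i,a)\to(j,aq)$ whenever $i\sim j$.

\begin{defi} A mesh module is a representation $M$ of this quiver such that each $M_p=\bigoplus_{\tau(y)=p}M_y$ is finite dimensional and each sequence
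\begin{equation}\label{mesh}M_{i,aq^{-1}}\longrightarrow\bigoplus_{j\sim i}M_{j,a}\longrightarrow M_{i,aq}\end{equation}
is a complex. It is exact if all these sequences are short exact. It is elementary if it is exact, non zero, and has no exact submodule other than $0$ and $M$.\end{defi}

A non zero exact module is non zero at every time. Its dimension function $g$ satisfies
\begin{equation}\label{rec}g(i,aq^{-1})+g(i,aq)=\sum_{j\sim i}g(j,a).\end{equation}
The subscript $>p$ on a mesh module, or on a function of the nodes, means that we replace it by $0$ at times $\leq p$.

\subsection{Reminder: reflection functors}\label{refl} We refer to \cite{BGP, DR, Ker}. Let $Q_p$ be the full subquiver on the nodes of times $p$ (the sources) and $p+1$ (the sinks). Each connected component of $Q_p$ has underlying graph $\Delta$ if $\Delta$ is bipartite, and the bipartite double cover of $\Delta$ otherwise. It is tame if $C$ is affine and wild if $C$ is indefinite. Representations of $Q_p$ are assumed to be finite dimensional.

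A representation $X$ of $Q_p$ extends to a mesh module $X^\rightarrow$ living at times $\geq p$: define inductively the last term of (\ref{mesh}) as the cokernel of the first map. Using kernels we obtain in the same way $X^\leftarrow$, living at times $\leq p+1$. The restrictions of these modules to the quivers $Q_r$ are the images of $X$ under successive reflection functors.

We call $X$ preprojective if $X^\leftarrow$ is finite dimensional, preinjective if $X^\rightarrow$ is finite dimensional, and regular if it has no non zero summand of either kind. The following facts are standard.

\begin{enumerate}
\item[(R1)] Each $X$ is the direct sum of a preprojective, a regular and a preinjective representation. There is no non zero map from one of these classes to an earlier one.
\item[(R2)] A given dimension vector contains only finitely many isomorphism classes of preprojective or preinjective representations.
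\item[(R3)] If $X$ is indecomposable and not regular, the solution of (\ref{rec}) which extends $\dim X$ takes a negative value. This happens at a time $<p$ if $X$ is preprojective.
\item[(R4)] Restriction to $Q_p$ is an equivalence from exact mesh modules to regular representations, compatible with short exact sequences.
\end{enumerate}

The quotient of an exact module by an exact submodule is exact. So by (R4) our elementary modules correspond to the elementary representations of Kerner-Lukas \cite{KL}.

Let $\mathcal{E}$ be the set of dimension functions of elementary mesh modules. The group $\CC^*$ acts on $\mathcal{E}$ by rescaling the spectral parameters.

\begin{prop}\label{count} The set $\mathcal{E}/\CC^*$ is finite and non empty. It has $3$ elements if $C$ is of type $A_n^{(1)}$ ($n\geq2$), and $4$ elements if $C$ is of type $D_n^{(1)}$ or $E_n^{(1)}$.\end{prop}

\demo A non zero regular representation of minimal dimension is elementary. An elementary module is indecomposable, so it lives on one connected component of the quiver of nodes. The group $\CC^*$ permutes these components transitively, and $q^2$ acts on dimension vectors as a Coxeter transformation.

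For a connected wild quiver, the dimension vectors of elementary representations form finitely many Coxeter orbits \cite{KL}.

For a tame quiver the elementary representations are the simple regular ones. Their dimension vectors are the null root, and one Coxeter orbit for each exceptional tube \cite{DR}. There are three exceptional tubes in types $D$ and $E$. If $\Delta$ is a cycle $\ZZ/(n+1)\ZZ$ there are two. They give the indicator functions of the sets $\{(p,aq^p)\}_{p\in\ZZ}$ and $\{(-p,aq^p)\}_{p\in\ZZ}$, which lie in different $\CC^*$-orbits.\qed

\subsection{Lattices} A lattice in an exact module $E$ is a submodule $M$ with $M_p=0$ for $p\ll0$ and $M_p=E_p$ for $p\gg0$. Put
$$\beta_i^-(M)=\sum_{\tau(a)\leq0}\dim M_{i,a},\quad\beta_i^+(M)=\sum_{\tau(a)>0}\dim(E/M)_{i,a},\quad\beta_i=\beta_i^--\beta_i^+.$$

\begin{lem}\label{fin} Let $E$ be elementary and let $i\in I$. The lattices of $E$ with given $\beta_j$ for all $j\neq i$ have only finitely many dimension functions.\end{lem}

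\demo Let $X$ be the restriction of $E$ to $Q_0$. We first show that for any subrepresentation $X'\subset X$, either $X'$ is preprojective or $X/X'$ is preinjective (compare \cite{KL}).

Suppose the contrary. By (R1), $X'$ has a regular summand $R\neq0$. The representation $X/R$ has no preprojective summand, and it is not preinjective because it maps onto $X/X'$. So $X/R=R'\oplus J$ with $R'\neq0$ regular and $J$ preinjective. The kernel of $X\to R'$ is an extension of $J$ by $R$, so it has no preprojective summand. It lies in $X$, so it has no preinjective summand. Hence it is regular and non zero, and $X$ is not elementary.

Now let $M$ be a lattice and $X'$ its restriction to $Q_0$. As $E$ is exact, the first map of (\ref{mesh}) is injective for $M$, and the second is surjective for $E/M$. So $M$ embeds in $(X')^\leftarrow$ at times $\leq1$, and $E/M$ is a quotient of $(X/X')^\rightarrow$ at times $\geq0$. By (R2) there is a constant $K$, independent of $M$, such that either $M_p=E_p$ for all $p\geq K$, or $M_p=0$ for all $p\leq-K$.

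In the first case all the $\beta_j^+$ are bounded, so the $\beta_j^-$ with $j\neq i$ are bounded. The injectivity gives $\beta_i^-\leq\sum_{j\sim i}\beta_j^-+\dim E_1$. It also shows that $M_p\neq0$ implies $M_{p+1}\neq0$. This leaves finitely many possibilities for $\dim M$. The second case is dual.\qed

\subsection{Statement}\label{stat} Let $g\in\mathcal{E}$. We call $\lambda\in\Hlie^*$ admissible if
$$m_0=e^\lambda\prod_{i,\ \tau(a)=0}Y_{i,a}^{g(i,aq)}\prod_{i,\ \tau(a)=1}Y_{i,a}^{-g(i,aq^{-1})}$$
is a monomial. This prescribes the $\lambda(\alpha_i^\vee)$, so $\lambda$ is unique when $\det C\neq0$.

Let $d$ be an integer valued function which differs from $g_{>0}$ at finitely many nodes. We put $m(d)=m_0A^{d-g_{>0}}$. By (\ref{rec}),
$$u_{i,a}(m(d))=d(i,aq)+d(i,aq^{-1})-\sum_{j\sim i}d(j,a).$$
Choose $p$ such that $d$ vanishes at times $\leq p$. Let $\mathrm{Rep}_p(g)$ be the vector space of representations of $Q_p$ with dimensions given by $g$. For $X\in\mathrm{Rep}_p(g)$ let $\Gr_d(X)$ be the projective scheme of submodules of $X^\rightarrow_{>p}$ of codimension $g_{>p}-d$. If $X$ is the restriction of an exact module $E$, this is the scheme $\Gr_d(E)$ of lattices of dimension $d$ in $E$.

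\begin{thm}\label{main} (1) For $g\in\mathcal{E}$ and $\lambda$ admissible there is a simple integrable $\U$-module $V(g,\lambda)$ which is neither of $l$-highest nor of $l$-lowest weight. Distinct pairs $(g,\lambda)$ give non isomorphic modules.

(2) Every simple integrable $\U$-module is isomorphic to some $L(m)$, $L(m)^\omega$ or $V(g,\lambda)$.

(3) The $\Gr_d(X)$ form a smooth family over a dense open subset of $\mathrm{Rep}_p(g)$, and
$$\chi_q(V(g,\lambda))=\sum_d\dim H^*(\Gr_d(X),\CC)^{\mathrm{inv}}\ m(d),$$
where $X$ lies in this subset and $\mathrm{inv}$ denotes the invariants of the monodromy. If $g=\dim E$, where $E$ is elementary and its restriction to $Q_0$ has no self-extension, the coefficient of $m(d)$ is the Euler characteristic of $\Gr_d(E)$.\end{thm}

Parts (1) and (3) are proved in section \ref{cons}, and part (2) in section \ref{class}.

\section{Local operators}\label{loc}

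We split the currents according to the nodes, and we control the times at which they can act. In this section $V$ is an integrable module.

\subsection{Localization of the currents} The following construction goes back to \cite{MY, You}. The kernel of $f\mapsto x_i^\pm[f]|_{V_m}$ has finite codimension in $\CC[t^{\pm1}]$, and it is an ideal by (\ref{hx}). By the Chinese remainder theorem we can write
$$x_i^\pm[f]=\sum_{a\in\CC^*}x^\pm_{(i,a)}[f],$$
where on each $V_m$ the sum is finite and $x^\pm_{(i,a)}[f]$ depends only on a finite jet of $f$ at $a$. So $x^\pm_{(i,a)}[f]$ makes sense for any rational function $f$ regular at $a$. On $V_m$ it agrees with $x_i^\pm[\tilde f]$ for a suitable Laurent polynomial $\tilde f$. By (\ref{hx}), $x_y^\pm[f]$ maps $V_m$ to $V_{mA_y^{\pm1}}$. We say that $x_y^\pm$ kills a subspace if all the $x_y^\pm[f]$ do.

By (\ref{xx}), the series $\phi_i^+(z)-\phi_i^-(z)$ is annihilated on $V_m$ by a non zero polynomial in $z$. Hence $\phi_i^\pm(z)$ are the two expansions of one rational function $\psi_i(z)$ with values in $\mathrm{End}(V_m)$. For $y=(i,a)$, the relations (\ref{hx}) and (\ref{xx}) become
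\begin{gather}
\psi_j(z)\,x_y^\pm[f]=x_y^\pm\Big[\Big(\frac{q^{C_{i,j}}z-t}{z-q^{C_{i,j}}t}\Big)^{\pm1}f\Big]\,\psi_j(z),\label{l1}\\
[x_y^+[f],x_{y'}^-[f']]=\frac{\delta_{y,y'}}{q-q^{-1}}\,\mathop{\mathrm{Res}}_{t=a}f(t)f'(t)\psi_i(t)\frac{dt}{t}.\label{l2}
\end{gather}

\begin{lem}\label{swap} Let $y=(i,a)$ and $y'=(j,b)$. Exclude the two cases ($i=j$, $a=bq^2$) and ($i\sim j$, $a=bq^{-1}$). Then on $V_m$ each $x_y^+[f]x_{y'}^+[f']$ is a linear combination of products $x_{y'}^+[f_1]x_y^+[f_2]$.\end{lem}

\demo If $C_{i,j}=0$ the operators commute. Otherwise, use variables $s$ for $x_i^+$ and $t$ for $x_j^+$. Relation (\ref{quad}) says that, for any Laurent polynomial $F(s,t)$, the product $x_i^+x_j^+$ evaluated on $(s-q^{C_{i,j}}t)F$ equals the product $x_j^+x_i^+$ evaluated on $(q^{C_{i,j}}s-t)F$. The factor $s-q^{C_{i,j}}t$ does not vanish at $(a,b)$. Take $F$ with the jet of $f(s)f'(t)/(s-q^{C_{i,j}}t)$ at $(a,b)$, and with zero jet at the finitely many other relevant points.\qed

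\subsection{Half line modules}\label{half}

\begin{defi} Let $p\in\ZZ$. A $p$-module is a direct sum $H=\bigoplus_mH_m$ of finite dimensional spaces indexed by monomials, with the following data, subject to (\ref{l1}) and (\ref{l2}):

i) commuting rational functions $\psi_i(z)$ with values in $\mathrm{End}(H_m)$, such that $\psi_i(z)-\Psi_i^m(z)$ is nilpotent and vanishes at $0$ and $\infty$;

ii) for each node $y=(i,a)$ of time $>p$, operators $x_y^\pm[f]:H_m\to H_{mA_y^{\pm1}}$ which depend linearly on a finite jet of $f$ at $a$.\end{defi}

Submodules are assumed to be graded. Let $W$ be a graded subspace stable under the $\psi_i(z)$. By (\ref{l1}) and (\ref{l2}), the submodule generated by $W$ is obtained by applying first the raising and then the lowering operators. The opposite order works as well.

A highest vector of weight $m$ is a non zero common eigenvector of the $\psi_i(z)$ in $H_m$ which is killed by all the $x_y^+$ of time $>p$.

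\begin{lem}\label{uniq} Two simple $p$-modules with highest vectors of the same weight $m$ are isomorphic. The isomorphism is unique up to a scalar.\end{lem}

\demo Let $w\in H$ and $w'\in H'$ be these vectors. The submodule of $H\oplus H'$ generated by $(w,w')$ is obtained by applying lowering operators, so its component of weight $m$ is the line through $(w,w')$. It therefore contains neither $H$ nor $H'$, and it is the graph of an isomorphism. Uniqueness follows from $\dim H_m=1$.\qed

\subsection{Propagation}

\begin{lem}\label{sl2} Let $W\subset V$ be stable under $\hat U_i$ and $\U^0$, and let $m$ occur in $W$.

i) There is a monomial $m'$ occurring in $W$ such that $m=m'\prod_aA_{i,aq}^{-n_a}$ with $0\leq n_a\leq u_{i,a}(m')$.

ii) If $u_{i,a}(m)<0$, then $mA_{i,b}$ occurs in $W$ for some $b$ with $\tau(b)<\tau(a)$.

iii) If $u_{i,a}(m)>0$, then $mA_{i,b}^{-1}$ occurs in $W$ for some $b$ with $\tau(b)>\tau(a)$.\end{lem}

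\demo Take the sum of the $W_{m''}$, where $m''/m$ is a product of $A_{i,a}^{\pm1}$. It is a finite dimensional $\hat U_i$-module, in which a monomial is determined by its variables of colour $i$. By \cite{CP1, FR}, the $q$-character of each composition factor is a product of sums of the form
$$\sum_{l=0}^k\ Y_{i,c}Y_{i,cq^2}\cdots Y_{i,cq^{2l-2}}\ Y^{-1}_{i,cq^{2l+2}}\cdots Y^{-1}_{i,cq^{2k}}.$$
In such a sum one passes from the term $l$ to the term $l-1$ by multiplying by $A^{-1}_{i,cq^{2l-1}}$. The three assertions are clear for one sum, and they pass to products.\qed

A block of weight $m$ is a non zero $\U^0$-stable subspace $W\subset V_m$. Let $c_W^\pm(i,a)$ be the largest value of $v(i,a)$ among the monomials $mA^{\pm v}$ occurring in $\hat U_i^\pm W$. The functions $c_W^\pm$ are non negative and have finite support.

\begin{prop}\label{cone} Let $W$ be a block of weight $m$. Then
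\begin{equation}\label{uc}u_{i,a}(m)=c_W^-(i,aq)-c_W^+(i,aq^{-1}).\end{equation}
Moreover, if $mA^{\pm v}$ occurs in $\U^\pm W$, then
\begin{equation}\label{ineq}v(i,aq^{\mp1})\leq c_W^\pm(i,aq^{\mp1})+\sum_{j\sim i}v(j,a).\end{equation}\end{prop}

\demo The space $\U^-\hat U_i^+W$ is stable under $\hat U_i$ and $\U^0$. Its monomials are of the form $mA^{-v'}$ with $v'\geq-c_W^+$. Let $mA^{-v}$ occur in $\U^-W$. Lemma \ref{sl2} i) gives such a $v'$, equal to $v$ in the colours other than $i$, with
$$v(i,aq)-v'(i,aq)\leq u_{i,a}(m)-v'(i,aq)-v'(i,aq^{-1})+\sum_{j\sim i}v(j,a).$$
Therefore
$$v(i,aq)\leq u_{i,a}(m)+c_W^+(i,aq^{-1})+\sum_{j\sim i}v(j,a).$$
For the monomials of $\hat U_i^-W$ the last sum is zero, so $c_W^-(i,aq)\leq u_{i,a}(m)+c_W^+(i,aq^{-1})$. The reverse inequality holds by symmetry. This proves (\ref{uc}), and then (\ref{ineq}) for $\U^-W$. The case of $\U^+W$ follows by symmetry.\qed

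\section{Construction of the modules $V(g,\lambda)$}\label{cons}

We compute the simple $p$-modules whose highest weight involves two consecutive times, and then let $p$ go to $-\infty$.

\subsection{Reminder: quiver varieties}\label{quiv} Fix $p$ and a dimension vector $\gamma$ of $Q_p$. Let $P$ be the forward extension of the representation of $Q_p$ which has dimension $\gamma$ at the sinks and is zero at the sources. It is a projective mesh module generated at time $p+1$. For $v$ with finite support let $Z_v$ be the projective variety of quotients of $P$ of dimension $v$, with its tautological quotient bundles $\mathcal{V}_y$.

For $j\in I$ and $r\in\ZZ$, define operators on $H^*(Z_v)=H^*(Z_v,\CC)$ by cup product with
$$\pi_{j,r}=\sum_{b,\xi}(be^{-\xi})^r,\qquad D_j(z)=\prod_{b,\xi}(z-be^{-\xi}),$$
where $b\in\CC^*$ and $\xi$ runs over the Chern roots of $\mathcal{V}_{j,b}$. Let $m^+$ be a dominant monomial whose variables have time $p$, with $u_{i,a}(m^+)=\gamma(i,aq)$ for $\tau(a)=p$.

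\begin{thm}[Nakajima {\cite[sections 7 and 13]{Nak}}]\label{nak} The varieties $Z_v$ are smooth and have no odd cohomology. The space $L=\bigoplus_vH^*(Z_v)$ is an integrable $\U$-module with $L_{m^+A^{-v}}=H^*(Z_v)$. The generator $h_{i,r}$ acts by
$$\frac{[r]_q}{r}\sum_au_{i,a}(m^+)a^r-\sum_j\frac{[rC_{i,j}]_q}{r}\,\pi_{j,r}.$$\end{thm}

In the language of \cite{Nak}, $L$ is the standard module attached to $m^+$, and $Z_v$ is a fixed locus in a quiver variety. The framing is concentrated at one time, so stability forces the maps out of the framing to vanish. The fixed locus therefore lies in the Lagrangian fibre, and taking dual vector spaces identifies it with $Z_v$.

The module $L$ is simple. Indeed, for $v\neq0$ the latest variables of $m^+A^{-v}$ have negative exponents, whereas every non zero subquotient of $L$ contains a dominant monomial. The $x_y^\pm$ of time $\leq p$ act by zero, so $L$ is also a simple $p$-module.

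\begin{lem}\label{bax} The operator $D_j(z)$ commutes with the $x_i^\pm[f]$ for $i\neq j$, and
$$D_j(z)x_j^-[f]=x_j^-[(z-t)f]D_j(z),\qquad x_j^+[f]D_j(z)=D_j(z)x_j^+[(z-t)f].$$\end{lem}

\demo The matrix $([rC_{i,j}]_q)_{i,j}$ is invertible for all but finitely many $r$. For these $r$, relation (\ref{hx}) gives $[\pi_{j,r},x_i^\pm[f]]=\mp\delta_{i,j}x_i^\pm[t^rf]$. On each $H^*(Z_v)$ both sides are exponential polynomials in $r$, so the equality holds for all $r$. Now use $D_j(z)=z^{\pi_{j,0}}\exp(-\sum_{r\geq1}\pi_{j,r}z^{-r}/r)$.\qed

\subsection{Slice modules} A slice monomial of dimension $\gamma$ is a monomial
$$m=e^\lambda\prod_{i,\ \tau(a)=p}Y_{i,a}^{\gamma(i,aq)}\prod_{j,\ \tau(b)=p}Y_{j,bq}^{-\gamma(j,b)}.$$

Let $X$ be a representation of $Q_p$ of dimension $\gamma$. For $\tau(b)=p$ we have $P_{j,bq^2}=\bigoplus_{i\sim j}X_{i,bq}$. So $X$ amounts to a collection of maps $X_{j,b}\to P_{j,bq^2}$, and $X^\rightarrow_{>p}$ is the quotient of $P$ by the submodule generated by their images. In this way $X$ defines a section of the bundle
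$$\mathcal{F}_v=\bigoplus_{j,\ \tau(b)=p}\mathrm{Hom}(\CC^{\gamma(j,b)},\mathcal{V}_{j,bq^2})$$
on $Z_v$. Its zero scheme $Z_v(X)$ parametrizes the quotients of $X^\rightarrow_{>p}$ of dimension $v$. As $X$ varies, these sections generate $\mathcal{F}_v$.

\begin{prop}\label{slice} There is a simple $p$-module $H(m)$ with a highest vector of weight $m$. It has the following properties.

i) The operators $\sum_{\tau(a)>p}x^\pm_{(i,a)}[f]$ satisfy (\ref{quad}) and the Serre relations.

ii) If $mA^{-v}$ occurs in $H(m)$, then $Z_v(X)\neq\emptyset$ for every $X$. If it does not occur, then $Z_v(X)=\emptyset$ for general $X$.

iii) For general $X$ we have $\dim H(m)_{mA^{-v}}=\dim H^*(Z_v(X))^{\mathrm{inv}}$.\end{prop}

\demo Put
$$R_j(t)=\frac{\Psi_j^m(t)}{\Psi_j^{m^+}(t)}=\prod_{\tau(b)=p}\Big(q^{-1}\frac{t-bq^2}{t-b}\Big)^{\gamma(j,b)}.$$
It is regular at all times $>p$. We define a new $p$-module $\tilde L$ on the space $L$. We keep the $x_y^-[f]$, replace $x^+_{(j,a)}[f]$ by $x^+_{(j,a)}[R_jf]$ and $\psi_j(z)$ by $R_j(z)\psi_j(z)$, and multiply the monomials by $m/m^+$. The relations (\ref{l1}) and (\ref{l2}) are preserved. So are (\ref{quad}) and the Serre relations, since they hold for all test functions.

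Consider the operator
$$\Theta=\prod_{j,\ \tau(b)=p}\big(q^{-\pi_{j,0}}D_j(bq^2)D_j(b)^{-1}\big)^{\gamma(j,b)}.$$
Here $D_j(b)$ is invertible because $\mathcal{V}_{j,b}=0$. The operator $\Theta$ fixes the highest vector and commutes with the $\psi_i(z)$. By lemma \ref{bax}, for $y$ of colour $j$ we have in $L$
$$\Theta\,x_y^-[f]=x_y^-[R_jf]\,\Theta,\qquad x_y^+[f]\,\Theta=\Theta\,x_y^+[R_jf].$$
So $\ker\Theta$ is a submodule of $\tilde L$.

Let $w$ be homogeneous with $\Theta w\neq0$. Since $L$ is simple, some product of raising operators of $L$ sends $\Theta w$ to a highest vector. The corresponding product in $\tilde L$ sends $w$ to a highest vector. As $\tilde L$ is generated by this vector, $H(m)=\tilde L/\ker\Theta$ is simple, and it satisfies i).

On $H^*(Z_v)$, the operator $\Theta$ is the cup product with the top Chern class $c(\mathcal{F}_v)$, up to an invertible class. So
\begin{equation}\label{euler}H(m)_{mA^{-v}}\simeq c(\mathcal{F}_v)\,H^*(Z_v).\end{equation}
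If some $Z_v(X)$ is empty, then $c(\mathcal{F}_v)=0$. For general $X$, Bertini's theorem shows that $Z_v(X)$ is smooth of class $c(\mathcal{F}_v)$. This class is non zero if $Z_v(X)\neq\emptyset$, since $Z_v$ is projective. This proves ii).

For general $X$ the space (\ref{euler}) is $\iota_*\iota^*H^*(Z_v)$, where $\iota:Z_v(X)\to Z_v$ is the inclusion. The total space of the family of all $Z_v(X)$ is a vector bundle over $Z_v$. So by the global invariant cycle theorem \cite[4.1.1]{Del}, the image of $\iota^*$ is $H^*(Z_v(X))^{\mathrm{inv}}$. The monodromy is semisimple \cite[4.2.6]{Del}, so the Poincar\'e pairing is non degenerate on this image. Hence $\iota_*$, which is adjoint to $\iota^*$, is injective on it. This proves iii).\qed

\subsection{Proof of theorem \ref{main} (1) and (3)}\label{lim} Let $g=\dim E$ with $E$ elementary, and let $\lambda$ be admissible. For each $p$, the monomial $m_p=m(g_{>p})$ is a slice monomial whose dimension is the restriction of $g$ to $Q_p$. Let $H^p=H(m_p)$.

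Apply proposition \ref{slice} ii) to the restriction $X$ of $E$, for which $X^\rightarrow_{>p}=E_{>p}$. It shows that every monomial of $H^p$ is of the form $m(d)$, where $d$ is the dimension of a lattice contained in $E_{>p}$.

Let $H'\subset H^{p-1}$ be the sum of the spaces of weight $m(d)$ with $d$ zero at time $p$. It is a $p$-module, and it is killed by the $x_y^-$ of time $p$. A non zero submodule of $H'$ generates $H^{p-1}$ by lowering and then raising. Only operators of time $>p$ can contribute to $H'$ in this process. So $H'$ is simple or zero.

The monomial $m_p$ occurs in $H^{p-1}$ by proposition \ref{slice} ii): for every $X\in\mathrm{Rep}_{p-1}(g)$, the part of time $p$ of $X^\rightarrow_{>p-1}$ is a quotient. It is the highest monomial of $H'$. By lemma \ref{uniq} we get an embedding $H^p\simeq H'\subset H^{p-1}$. We define
$$V(g,\lambda)=\bigcup_{p}H^p.$$
Its component of weight $m(d)$ is that of $H^p$, as soon as $d$ vanishes at times $\leq p$.

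The operators $\psi_i(z)$ and $x_y^\pm[f]$, for all nodes $y$, act on $V(g,\lambda)$. We let $k_h$ act according to the factor $e^\mu$ of each monomial. For a lattice $M$, the weight $\mu$ of $m(\dim M)$ is $\lambda+\sum_i\beta_i(M)\alpha_i$. So by lemma \ref{fin} the weight spaces are finite dimensional and the $\alpha_i$-strings of weights are finite. In particular the sums $x^\pm_{i,r}=\sum_ax^\pm_{(i,a)}[t^r]$ are finite on each vector.

Let $\phi_i^+(z)$ and $\phi_i^-(z)$ act by the expansions of $\psi_i(z)$ at $\infty$ and $0$. Relation (\ref{hx}) follows from (\ref{l1}). Relation (\ref{xx}) follows from (\ref{l2}) and the residue theorem, since all $a\in\CC^*$ are now present. A given instance of (\ref{quad}) or of a Serre relation, applied to a given vector, can be computed in $H^p$ for $p\ll0$. It holds there by proposition \ref{slice} i). So $V(g,\lambda)$ is an integrable $\U$-module. It is simple because all the $H^p$ are.

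The heights of the weights of the $m_p$ are unbounded in both directions. So $V(g,\lambda)$ is neither of $l$-highest nor of $l$-lowest weight.

Fix a monomial $m(d)$ of $V(g,\lambda)$ and write the other ones as $m(d)A^v$. The extreme values of $v(y)$ are $-d(y)$ and $g(y)-d(y)$. So the $q$-character determines $d$ and $g$, and then $m_0$ and $\lambda$. This proves (1).

The formula in (3) is proposition \ref{slice} iii). Suppose that $X$ has no self-extension. Then its orbit is open and its stabilizer is connected, so the monodromy is trivial. In this case $H^*(Z_v(X))$ is a quotient of $H^*(Z_v)$. It has no odd part, so its dimension is the Euler characteristic.\qed

\section{Classification}\label{class}

In this section $V$ is a simple integrable module. We first show that the past and the future of $V$ exclude each other. We then use this to find the highest vectors of its half line modules.

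\subsection{Profiles} Fix a monomial $m^\circ$ of $V$ and put $W^\circ=V_{m^\circ}$. Then $V=\U^+\U^-W^\circ=\U^-\U^+W^\circ$. A profile is a function $v$ with finite support such that $m^\circ A^{-v}$ occurs in $V$. It is active at time $p$ if it is non zero at some node of time $p$.

\begin{lem}\label{bound} For each $p$, the profiles have only finitely many restrictions to time $p$. There is $K>0$ such that all profiles are $\leq0$ at times $\leq-K$ and $\geq0$ at times $\geq K$.\end{lem}

\demo Apply (\ref{ineq}) to $W^\circ$ and use induction on the time. The profiles of $\U^-W^\circ$ are bounded above by a fixed function, which vanishes at all sufficiently early times and has finite support at each time. Raising operators decrease the profile, so this function bounds all profiles of $V$. A lower bound follows by symmetry.\qed

We enlarge $K$ so that the variables of $m^\circ$ have times strictly between $-K$ and $K$. For $p\leq-K$ let $V^p$ be the sum of the $V_m$ whose profile vanishes at all times $\leq p$. Then $V$ is the union of the $V^p$.

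\begin{lem}\label{vp} The space $V^p$ is stable under $\U^-$, and it is a simple $p$-module.\end{lem}

\demo By lemma \ref{bound} the $x_y^-$ of time $\leq p$ kill $V^p$. If $W\subset V^p$ is a block, then $V=\U^+\U^-W$. A product of raising operators maps $V^p$ into itself if they all have time $>p$, and into the sum of the other $V_m$ otherwise. So $W$ generates $V^p$ as a $p$-module.\qed

\subsection{Confinement}

\begin{prop}\label{conf} There is $N\geq K$ such that no profile is active both at a time $\leq-N$ and at a time $\geq N$.\end{prop}

\demo For a profile $v$ put $G_p=-\sum_{i,\,\tau(a)=p}\theta_iv(i,a)$. Let $B$ be an integer which bounds $|G_{-K}|$ and $|G_K|$ for all profiles, and let $N=K+B+1$. Suppose that the profile of a monomial $m$ of $V$ is active at a time $\leq-N$ and at a time $\geq N$. We will produce infinitely many monomials of $V$ with weights in a finite set.

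\smallskip

{\it Step 1: a cut in the past.} We have $G_{-N}\geq0$ and $G_{-K}\leq B$. So there is $n$ with $-N\leq n<-K$ and $G_{n+1}\leq G_n$. The variables of time $\leq n$ of a monomial will be called its left part. Put
$$\nu_i=\sum_{\tau(a)\leq n}u_{i,a}(m),\qquad\ell=\sum_i\theta_i\nu_i.$$
We have $v\leq0$ at times $\leq-K$, and $\sum_{i\sim j}\theta_i\geq2\theta_j$. Hence
$$\ell\leq\sum_{p\leq n}(G_{p+1}+G_{p-1}-2G_p)=G_{n+1}-G_n\leq0.$$
Moreover the left part of $m$ is not trivial: if $r$ is the first active time, it contains a variable of time $r-1$. So it has a negative exponent.

Suppose that the left part has a negative exponent in colour $i$. By lemma \ref{sl2} ii) we can multiply $m$ by some $A_{i,b}$ with $\tau(b)<n$ and get a monomial of $V$. We call this a left move of colour $i$. It changes only the left part, adds the $i$-th column of $C$ to $\nu$, and adds $(C\theta)_i\leq0$ to $\ell$. The profile stays active at a time $\leq-N$. So left moves can be continued forever, and a move of colour $i$ is available whenever $\nu_i<0$.

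\smallskip

{\it Step 2: steering.} We claim that there is a constant $D$, depending only on the initial $\nu$, with the following property. For each $k\geq0$ there is a sequence of left moves in which the number of moves of colour $i$ differs from $k\theta_i$ by at most $D$, for all $i$.

We always move in a colour with $\nu_i<0$ if there is one. If there is none, then $\nu=0$ because $\ell\leq0$, and we make any available move. A move of colour $i$ then leaves $\nu_i\leq2$ and increases no other coordinate. So all the $\nu_i$ stay below a constant $\nu_{\max}$.

Suppose that $C$ is affine. Then $\ell$ is constant, so $\nu$ stays bounded. The vector which counts the moves therefore stays at bounded distance from the line $\ker C=\QQ\theta$. It suffices to stop after $k\sum_i\theta_i$ moves.

Suppose that $C$ is indefinite. Then $\ell$ decreases at each move. Given $S$, we reach $\nu_i\leq-4S$ for some $i$, after a number of moves bounded in terms of $S$ and the initial $\nu$. Now make $S$ moves of colour $i$. This leaves $\nu_i\leq-2S$, and gives $\nu_j\leq\nu_{\max}-S$ for $j\sim i$. Repeat this along a spanning tree of $\Delta$, with successively smaller values in place of $S$. If $S$ was large enough, we arrive at $\nu_j\leq-2\theta_j$ for all $j$. From there we can make $\theta_j$ moves of each colour $j$. This batch adds $C\theta$ to $\nu$, so it can be repeated $k$ times. The claim is proved.

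\smallskip

{\it Step 3: conclusion.} By symmetry there are right moves, which multiply by some $A_{i,b}^{-1}$ and satisfy the same claim. They only involve variables of times $>K$, which the left moves do not change. For each $k$, make the left moves and then the right moves given by the claim. The resulting monomials of $V$ have weights in a finite set. Infinitely many of them are distinct, because the number of left moves is unbounded. This contradicts the finite dimensionality of the weight spaces.\qed

\subsection{Sweeping towards the past} From now on we suppose that $V$ is neither of $l$-highest nor of $l$-lowest weight.

\begin{defi} A block $W$ is $p$-clean if the $x_y^+$ of time $<p$ kill $W$, and the $x_y^+$ of time $>p$ kill $\U^+W$.\end{defi}

\begin{lem}\label{start} There is a $T$-clean block for some $T\geq N$.\end{lem}

\demo The space $\U^-W^\circ$ is infinite dimensional, since $V$ is not of $l$-lowest weight. By lemma \ref{bound}, some profile has a last active time $T\geq N$. Consider all the profiles which agree with it at times $\geq T$. They vanish at times $\leq-N$ by proposition \ref{conf}, so there are finitely many. Let $v$ be a minimal one, and $W=V_{m^\circ A^{-v}}$.

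The $x_y^+$ of time $<T$ kill $W$ by minimality. Those of time $>T$ kill $\U^+W$, because $v$ vanishes at these times and all profiles are $\geq0$ there.\qed

\begin{lem}\label{sweep} Let $W$ be $p$-clean. Then $c_W^+$ is supported at time $p$. Moreover the space generated from $W$ by the $x_y^+$ of time $p$ contains a $(p-1)$-clean block.\end{lem}

\demo Let $\tilde W$ be this space. It is finite dimensional by lemma \ref{bound}. By lemma \ref{swap}, an operator $x_y^+$ of time $<p$ can be moved to the right of those of time $p$ and of the same colour. So $\hat U_i^+W\subset\tilde W$, which is the first assertion. Similarly an operator of time $\leq p-2$ can be moved to the right of all those of time $p$, so it kills $\tilde W$.

Let $W'$ be a component of $\tilde W$ with minimal profile. It is killed by the $x_y^+$ of time $p$, and hence by all the $x_y^+$ of time $\neq p-1$.

Consider a vector obtained from $W'$ by raising operators of colour $i$ and time $p-1$. Let $y$ be of colour $i$ and time $\neq p-1$. If $\tau(y)=p+1$, then $x_y^+$ kills this vector because it lies in $\U^+W$. Otherwise $x_y^+$ kills it by lemma \ref{swap}. So $c_{W'}^+$ is supported at time $p-1$.

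Now apply (\ref{ineq}) to $\U^+W'$, with descending induction on the time. It shows that no $A_y$ of time $\geq p$ is involved in $\U^+W'$. Hence $W'$ is $(p-1)$-clean.\qed

We obtain $p$-clean blocks $W_p$ for all $p\leq T$. Their weights $m_p$ satisfy
\begin{equation}\label{step}m_{p-1}=m_p\prod_{\tau(y)=p}A_y^{g(y)}\end{equation}
for a function $g\geq0$ defined at times $\leq T$. This function is non zero at each time $p\leq T$, since otherwise $W_{p-1}\subset W_p$ would be killed by all the $x_y^+$.

For $p<-N$ the profile of $m_p$ vanishes at times $\leq p$ and equals $-g$ at time $p+1$. In particular $W_p$ contains a highest vector of $V^p$.

\begin{lem}\label{isslice} For $p<-N$, the monomial $m_p$ is a slice monomial whose dimension is the restriction of $g$ to $Q_p$. Equation (\ref{rec}) holds for $\tau(a)<-N$.\end{lem}

\demo The description of the profile shows that $m_p$ has no variable of time $<p$, and that $u_{i,a}(m_p)=g(i,aq)$ for $\tau(a)=p$. By (\ref{uc}) and lemma \ref{sweep}, its exponents at times $\geq p+2$ are non negative.

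Suppose that one of them is positive. Then $\ell'=\sum_{i,\,\tau(a)\geq p+2}\theta_iu_{i,a}$ is positive. As long as $\ell'>0$, lemma \ref{sl2} iii) allows us to multiply by some $A_{i,b}^{-1}$ with $\tau(b)\geq p+3$. This adds $-(C\theta)_i\geq0$ to $\ell'$, so it can be repeated forever. By lemma \ref{bound} we reach a profile which is active at a time $\geq N$. It is still active at time $p+1\leq-N$, contrary to proposition \ref{conf}.

So $m_p$ has no variable of time $\geq p+2$. In the same way $m_{p-1}$ has none of time $p+1$. Then (\ref{step}) gives $u_{i,a}(m_p)=-g(i,aq^{-1})$ for $\tau(a)=p+1$. Finally, comparing the exponents of time $p$ in (\ref{step}) gives $-g(i,aq^{-1})=g(i,aq)-\sum_{j\sim i}g(j,a)$.\qed

\subsection{Proof of theorem \ref{main} (2)} Put $p=-N-2$. By lemmas \ref{uniq}, \ref{vp} and \ref{isslice} we have $V^p\simeq H(m_p)$.

Choose a representation $X$ of $Q_p$, with dimensions given by $g$, which satisfies two conditions. First, it is general in the sense of proposition \ref{slice} ii) for each of the countably many relevant $v$. Second, the map $X_{j,b}\to\bigoplus_{i\sim j}X_{i,bq}$ is injective at each source; the dimensions allow this by (\ref{rec}). The monomials of $V^p$ are then exactly the $m_pA^{-v}$, where $v$ is the dimension of a finite dimensional quotient of $X^\rightarrow_{>p}$.

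The representation $X$ is not preinjective. Otherwise $V^p$ would be finite dimensional and stable under $\U^-$, and $V$ would be of $l$-lowest weight. On the other hand:
\begin{equation}\label{key}\text{if $X'\subset X$ is non zero at time $p+1$, then $X/X'$ is preinjective.}\end{equation}
Indeed, suppose that $X/X'$ is not preinjective. Then $(X/X')^\rightarrow_{>p}$ is a quotient of $X^\rightarrow_{>p}$ which is non zero at every time $>p$. Truncate it after time $N$. The corresponding profile of $V$ is active at time $N$. It is also active at time $p+1$, because $X'$ is non zero there. This contradicts proposition \ref{conf}.

Write $X=X_1\oplus X_2$ with $X_1$ indecomposable and not preinjective. By (\ref{key}), $X_2$ vanishes at the sinks. By the injectivity at the sources, $X_2=0$. Since $g\geq0$ solves (\ref{rec}) in the past, (R3) shows that $X$ is not preprojective. So $X$ is regular.

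Let $E$ be the exact mesh module extending $X$. A non zero proper exact submodule of $E$ would contradict (\ref{key}). So $E$ is elementary. By (\ref{rec}) its dimension function $\bar g\in\mathcal{E}$ agrees with $g$ at times $\leq p+1$.

There is a unique admissible $\lambda$ such that $m_p=m(\bar g_{>p})$. By (\ref{step}) we then have $m_r=m(\bar g_{>r})$ for all $r\leq p$. Lemma \ref{uniq} gives isomorphisms from the $V^r$ to the $r$-modules $H^r\subset V(\bar g,\lambda)$ of section \ref{lim}. They are unique up to scalars, so we can choose them compatible with the inclusions. Their union commutes with the $k_h$, the $\psi_i(z)$ and all the $x_y^\pm[f]$. Hence $V\simeq V(\bar g,\lambda)$.\qed

\section{Consequences and examples}\label{ex}

\subsection{Quantum toroidal algebras} We say that two modules are in the same family if one is obtained from the other by rescaling the spectral parameters and by shifting all weights by an element of $\Hlie^*$ which vanishes on the coroots. When $C$ is affine, the level of a simple module is the value of $\sum_i\theta_i\mu(\alpha_i^\vee)$ on any of its weights $\mu$.

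\begin{cor} Let $C$ be of type $A_n^{(1)}$ ($n\geq2$), $D_n^{(1)}$ or $E_n^{(1)}$. A simple integrable module of positive (resp. negative) level is of $l$-highest (resp. $l$-lowest) weight. The simple integrable modules of level zero and of dimension $>1$ form exactly three families in type $A$, and exactly four in types $D$ and $E$.\end{cor}

\demo The level of $L(m)$ is positive unless $m$ has no variable, in which case $L(m)$ is one dimensional. For $g\in\mathcal{E}$ put $G_p=\sum_{i,\,\tau(a)=p}\theta_ig(i,a)$. By (\ref{rec}) this is an affine function of $p$. It is non negative, so it is constant. The level of $V(g,\lambda)$ is therefore $G_1-G_0=0$. We conclude by theorem \ref{main} and proposition \ref{count}.\qed

\subsection{Quantum Kac-Moody algebras} The $k_h$ and $x^\pm_{i,0}$ define an action of $\U_q(\Glie)$ on any $\U$-module. For hyperbolic algebras of rank two, a result related to the next one was obtained with crystals in \cite{SY}.

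\begin{cor} Suppose that $\Delta$ is bipartite and not of finite type, for example of type $E_n$ with $n\geq10$. Then $\U_q(\Glie)$ has a simple integrable module with finite dimensional weight spaces which has neither a highest nor a lowest weight.\end{cor}

\demo Take any $V(g,\lambda)$, and let $\lambda_p$ be the weight of $m_p$. The support of $g$ lies in one component of the quiver of nodes. Its nodes $(i,a)$ of time $p$ have distinct and pairwise non adjacent colours, and for them $\lambda_p(\alpha_i^\vee)=-g(i,a)$. So $\lambda_{p-1}$ is the image of $\lambda_p$ under a product of commuting simple reflections. The heights in the Weyl group orbit of $\lambda$ are therefore unbounded in both directions. Any simple $\U_q(\Glie)$-subquotient in which the weight $\lambda$ occurs has the required property.\qed

\subsection{Examples} We write $Y_{i,p}$ for $Y_{i,aq^p}$, and we omit the factors $e^\lambda$.

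\smallskip

{\it Cycles.} Let $\Delta$ be the cycle $\ZZ/n\ZZ$, $n\geq3$. The two exceptional tubes give modules $E$ which are one dimensional at each time. Their only lattices are the $E_{>p}$. We recover the vector representation and its mirror image, with $q$-characters
$$\sum_{p\in\ZZ}Y_{\pm(p+1),p}\,Y^{-1}_{\pm p,p+1}.$$
For the third family $g$ is equal to $1$ on a whole component. If $n$ is even it is Mansuy's family with $\ell=n/2$. It also exists for $n$ odd, and it then contains the monomial $\prod_{i}Y_{i,0}Y_{i,1}^{-1}$.

\smallskip

{\it Type $D_4^{(1)}$.} Let $c$ be the central vertex and $1,2,3,4$ the leaves. There is an elementary module whose spaces have dimension at most $1$, supported on the colours $1,2$ at times $4k$, on $c$ at odd times, and on $3,4$ at times $4k+2$. Listing its lattices gives
$$\chi_q=\sum_{p\in4\ZZ}\big(F_p^{12|34}+F_{p+2}^{34|12}\big),$$
where
$$F_p^{ij|kl}=Y_{c,p}Y_{i,p+1}^{-1}Y_{j,p+1}^{-1}+Y_{c,p+2}^{-1}Y_{k,p+1}Y_{l,p+1}+Y_{k,p+3}^{-1}Y_{l,p+1}+Y_{k,p+1}Y_{l,p+3}^{-1}.$$
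There are eight monomials in each period. The three ways of pairing the leaves give three families. The fourth comes from the null root and contains $Y_{c,0}^2Y_{1,1}^{-1}Y_{2,1}^{-1}Y_{3,1}^{-1}Y_{4,1}^{-1}$.

\smallskip

{\it An indefinite type.} Let $\Delta$ be the star with centre $c$ and five leaves. Let $X$ be the indecomposable representation with dimension $1$ on the leaves $1,2$ at time $0$ and on $c$ at time $1$. The corresponding solution of (\ref{rec}) is non negative, and its values at the centre are $\dots,13,5,2,1,1,2,5,13,\dots$. So $X$ is regular by (R3). Its proper subrepresentations are projective, so it is elementary. We obtain a simple integrable module, with neither a highest nor a lowest weight, which contains the monomial $Y_{c,0}Y_{1,1}^{-1}Y_{2,1}^{-1}$. As $X$ has no self-extension, its $q$-character is the generating series of the Euler characteristics of the varieties of lattices.

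\begin{thebibliography}{FJMM}

\bibitem[BGP]{BGP} I. N. Bernstein, I. M. Gelfand and V. A. Ponomarev, {\it Coxeter functors and Gabriel's theorem}, Russian Math. Surveys 28 (1973).

\bibitem[Cha]{Cha} V. Chari, {\it Integrable representations of affine Lie-algebras}, Invent. Math. 85 (1986).

\bibitem[CG]{CG} V. Chari and J. Greenstein, {\it Quantum loop modules}, Represent. Theory 7 (2003).

\bibitem[CP1]{CP1} V. Chari and A. Pressley, {\it Quantum affine algebras}, Comm. Math. Phys. 142 (1991).

\bibitem[CP2]{CP2} V. Chari and A. Pressley, {\it A guide to quantum groups}, Cambridge University Press (1994).

\bibitem[Del]{Del} P. Deligne, {\it Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[DR]{DR} V. Dlab and C. M. Ringel, {\it Indecomposable representations of graphs and algebras}, Mem. Amer. Math. Soc. 173 (1976).

\bibitem[Dri]{Dri} V. G. Drinfel'd, {\it A new realization of Yangians and of quantum affine algebras}, Soviet Math. Dokl. 36 (1988).

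\bibitem[FJMM]{FJMM} B. Feigin, M. Jimbo, T. Miwa and E. Mukhin, {\it Representations of quantum toroidal $\mathfrak{gl}_n$}, J. Algebra 380 (2013).

\bibitem[FT]{FT} M. Finkelberg and A. Tsymbaliuk, {\it Multiplicative slices, relativistic Toda and shifted quantum affine algebras}, Progr. Math. 330 (2019).

\bibitem[FH]{FH} E. Frenkel and D. Hernandez, {\it Baxter's relations and spectra of quantum integrable models}, Duke Math. J. 164 (2015).

\bibitem[FR]{FR} E. Frenkel and N. Reshetikhin, {\it The $q$-characters of representations of quantum affine algebras and deformations of $\mathcal{W}$-algebras}, Contemp. Math. 248 (1999).

\bibitem[GKV]{GKV} V. Ginzburg, M. Kapranov and E. Vasserot, {\it Langlands reciprocity for algebraic surfaces}, Math. Res. Lett. 2 (1995).

\bibitem[H1]{Her} D. Hernandez, {\it Representations of quantum affinizations and fusion product}, Transform. Groups 10 (2005), arXiv:math/0312336.

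\bibitem[H2]{Her2} D. Hernandez, {\it Quantum toroidal algebras and their representations}, Selecta Math. 14 (2009).

\bibitem[HJ]{HJ} D. Hernandez and M. Jimbo, {\it Asymptotic representations and Drinfeld rational fractions}, Compos. Math. 148 (2012).

\bibitem[HN]{HN} D. Hernandez and A. Negu\c{t}, {\it Borel and shifted category $\mathcal{O}$}, arXiv:2603.00928.

\bibitem[HZ]{HZ} D. Hernandez and H. Zhang, {\it Shifted Yangians and polynomial $R$-matrices}, Publ. Res. Inst. Math. Sci. 60 (2024).

\bibitem[Jin]{Jin} N. Jing, {\it Quantum Kac-Moody algebras and vertex representations}, Lett. Math. Phys. 44 (1998).

\bibitem[Kac]{Kac} V. Kac, {\it Infinite dimensional Lie algebras}, 3rd edition, Cambridge University Press (1990).

\bibitem[Ker]{Ker} O. Kerner, {\it Representations of wild quivers}, CMS Conf. Proc. 19 (1996).

\bibitem[KL]{KL} O. Kerner and F. Lukas, {\it Elementary modules}, Math. Z. 223 (1996).

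\bibitem[Man]{Man} M. Mansuy, {\it Quantum extremal loop weight modules and monomial crystals}, Pacific J. Math. 267 (2014).

\bibitem[Mik]{Mik} K. Miki, {\it Representations of quantum toroidal algebra $U_q(sl_{n+1,\mathrm{tor}})$ $(n\geq2)$}, J. Math. Phys. 41 (2000).

\bibitem[MY]{MY} E. Mukhin and C. A. S. Young, {\it Affinization of category $\mathcal{O}$ for quantum groups}, Trans. Amer. Math. Soc. 366 (2014).

\bibitem[N1]{Nak} H. Nakajima, {\it Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. 14 (2001).

\bibitem[N2]{Nak2} H. Nakajima, {\it Quiver varieties and cluster algebras}, Kyoto J. Math. 51 (2011).

\bibitem[Neg]{Neg} A. Negu\c{t}, {\it A new new coproduct on quantum loop algebras}, arXiv:2602.01130.

\bibitem[Rao]{Rao} S. Eswara Rao, {\it Classification of irreducible integrable modules for toroidal Lie algebras with finite dimensional weight spaces}, J. Algebra 277 (2004).

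\bibitem[SY]{SY} D. Sagaki and D. Yu, {\it Path model for an extremal weight module over the quantized hyperbolic Kac-Moody algebra of rank 2}, Comm. Algebra 49 (2021).

\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, {\it Schur duality in the toroidal setting}, Comm. Math. Phys. 182 (1996).

\bibitem[You]{You} C. A. S. Young, {\it Quantum loop algebras and $\ell$-root operators}, Transform. Groups 20 (2015).

\end{thebibliography}

\end{document}
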